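\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\uExt}{\underline{\operatorname{Ext}}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\proj}{{\sf proj}\,}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{{\sf A}}
\newcommand{\sD}{{\sf D}}
\newcommand{\sF}{{\sf F}}
\newcommand{\sG}{{\sf G}}
\newcommand{\sT}{{\sf T}}
\newcommand{\sW}{{\sf W}}

\numberwithin{equation}{section}

\begin{document}

\title[Noncommutative Gorenstein curves]{Noncommutative Gorenstein curves: coherence and pseudo-Anosov geometry}
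\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field. Piontkovski's noncommutative projective lines and Polishchuk's noncommutative elliptic curves with real multiplication have coordinate rings which are Gorenstein of dimension two but grow exponentially. We develop a structure theory for two-dimensional connected graded Gorenstein $k$-algebras, assuming no chain condition, growth bound or smoothness. We prove that every such algebra is coherent and has a rational Hilbert series, and that it either is noetherian of Gelfand--Kirillov dimension two or grows exponentially. If all of its infinite-dimensional coherent modules have positive rank, we show that its Proj is a tilt of a noetherian category and that the degree shift is a pseudo-Anosov autoequivalence. In the other direction, we attach such an algebra to every pseudo-Anosov homeomorphism of a surface. Its growth rate is the stretch factor.
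\end{abstract}

\maketitle

\section{Introduction}
We work over an algebraically closed field $k$. The following facts about projective curves are classical.

\begin{proposition} \label{prop.classical}
Let $B$ be a commutative connected graded Gorenstein domain of Krull dimension two, generated in degree one. Then
\begin{enumerate}
\item $B$ is noetherian,
\item finitely generated graded $B$-modules have rational Hilbert series, and
\item coherent sheaves on $\operatorname{Proj}B$ have Harder--Narasimhan filtrations with respect to degree and rank, and twisting by $\cO(1)$ acts on this pair of invariants by a unipotent matrix.
\end{enumerate}
\end{proposition}
We will determine what becomes of these statements when $B$ is noncommutative and its growth is unrestricted.

Noetherian noncommutative curves are well understood. Artin and Stafford \cite{AS} described the graded domains of Gelfand--Kirillov dimension two, and Reiten and Van den Bergh \cite{RV} classified the noetherian hereditary categories with Serre duality. Two families show that there is more to the subject. The first consists of Zhang's regular algebras of dimension two \cite{Zh}. Piontkovski \cite{Pi1} proved them coherent and used them to define the projective lines $\mathbb{P}^1_d$; see also Minamoto \cite{Mi}. The second consists of Polishchuk's coordinate rings of the noncommutative elliptic curves ${\sf C}^{\theta}$, where $\theta$ is a quadratic irrational \cite{Po2}. Here ${\sf C}^{\theta}$ is a tilt of the category of coherent sheaves on an elliptic curve, and the degree shift acts on degree and rank by a hyperbolic matrix. Chan and Nyman \cite{CN} connect the two families by double covers, which they build from two-periodic elliptic helices, and they observe that their construction reaches only real quadratic $\theta$.

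All of these nonnoetherian curves are hereditary, and van Roosmalen \cite{vR} has classified the numerically finite hereditary categories with Serre duality up to derived equivalence. For a general graded algebra, however, one does not know that there is an abelian category of coherent sheaves, nor that its numerical invariants form a lattice of finite rank. By a {\it Gorenstein curve} we will mean a connected graded algebra which satisfies the Artin--Schelter Gorenstein condition in dimension two, together with the two finiteness conditions needed for local duality (Definition \ref{def.curve}). It need not be a domain, and its global dimension may be infinite.

\begin{question} \label{question.main}
Does Proposition \ref{prop.classical} have an analogue for every Gorenstein curve? How typical are $\mathbb{P}^1_d$ and ${\sf C}^{\theta}$?
\end{question}

We let $\lambda := \limsup (\dim B_n)^{1/n}$ denote the {\it growth rate} of $B$. Our versions of Proposition \ref{prop.classical}(1) and (2) need no further hypothesis (Theorems \ref{thm.coherent}, \ref{thm.rational} and \ref{thm.noetherian}):

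\begin{theorem} \label{intro.A}
Let $B$ be a Gorenstein curve. Then
\begin{enumerate}
\item $B$ is left and right graded coherent,
\item finitely presented graded $B$-modules have rational Hilbert series, and $\lambda$ is an algebraic unit whose conjugates $z$ satisfy $\lambda^{-1} \leq |z| \leq \lambda$, and
\item $B$ is noetherian if and only if $\lambda=1$. In this case $\operatorname{GKdim}B=2$.
\end{enumerate}
\end{theorem}
For algebras of finite global dimension, (1) is Piontkovski's theorem, which is the two-dimensional case of a conjecture of Bondal (see \cite{Pi1}, and \cite{Ge} for higher dimensions). In that case rationality can be read off from a finite free resolution. In general there is no such resolution. Instead we prove that every object of bounded slope can be filtered by objects having only finitely many Hilbert functions (Proposition \ref{prop.small}). This is the main technical step of the paper.

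To state our version of Proposition \ref{prop.classical}(3), we need one more notion.

\begin{definition} \label{def.pure}
The {\it rank} of a finitely presented graded module $M$ is the limit of the ratio of Hilbert series $h_M(t)/h_B(t)$ as $t$ increases to $\lambda^{-1}$. We call $B$ {\it pure} if every such left or right module of rank zero is finite-dimensional.
\end{definition}

The modules of rank zero form a Serre subcategory stable under the degree shift. Thus a curve which is not pure resembles a reducible mapping class. The next result (Theorem \ref{thm.stability} and Corollary \ref{cor.tilt}) completes the analogy with the Nielsen--Thurston classification, and says that every pure curve has the shape of ${\sf C}^{\theta}$.

\begin{theorem} \label{intro.B}
Let $B$ be a pure Gorenstein curve. Then $\lambda>1$, and $\proj B$ is the heart of a Bridgeland stability condition with the support property, on whose central charge the degree shift acts by $\operatorname{diag}(\lambda^{-1},\lambda)$. Moreover, $\proj B$ is a tilt of a noetherian heart in $D^b(\proj B)$.
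\end{theorem}
In the language of \cite{DHKK}, the degree shift is a pseudo-Anosov autoequivalence. As an application, we show that a connected graded algebra is coherent whenever its quotient by a regular normal element is a pure Gorenstein curve (Corollary \ref{cor.lift}). This is a substitute for the lifting of the noetherian property in \cite{ATV}.

Finally, we show that the analogy with surfaces can be made literal (Theorem \ref{thm.pA}):

\begin{theorem} \label{intro.C}
Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed oriented surface with marked points, and let $\Phi$ be the induced autoequivalence of the Fukaya category. There is a closed geodesic $\cO$ such that $\bigoplus_{n \geq 0}\Hom(\cO,\Phi^n\cO)$ is a pure Gorenstein curve, of Gorenstein parameter zero, whose growth rate is the stretch factor of $f$.
\end{theorem}
This is modelled on Polishchuk's theorem \cite{Po2}, in which a hyperbolic element of $SL_2(\mathbb{Z})$ plays the role of $f$. Its proof relies on the stability conditions of Haiden, Katzarkov and Kontsevich \cite{HKK}. Since stretch factors have unbounded algebraic degree \cite{St}, the quadratic irrationalities of \cite{Po2} and \cite{CN} are far from typical, even among curves with trivial canonical sheaf. We do not classify pure curves up to isomorphism, and for curves of exponential growth which are not pure we prove only Theorem \ref{intro.A}.

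\medskip
\noindent
{\it Notation and conventions:} Algebras are connected graded, and modules are graded right modules unless we say otherwise. We write $M(m)_n=M_{m+n}$, $M'$ for the graded vector space dual, $\uExt$ for the sum of the $\Ext$ groups over all degree shifts, and $M^{\vee}:=\uHom(M,B)$. The derived functors of $\Gamma_{\fm}:=\varinjlim \uHom(B/B_{\geq r},-)$ are denoted $H^i_{\fm}$. If $B$ is coherent, $\proj B$ is the category of finitely presented modules modulo finite-dimensional ones, $\pi$ is the quotient functor, and $\cO:=\pi B$.

\section{Definition and basic properties of Gorenstein curves}
In this section we define Gorenstein curves, record the form which local duality takes for them, and prove that they are coherent.

\begin{definition} \label{def.curve}
A connected graded algebra $B$ is a {\it Gorenstein curve}, with {\it Gorenstein parameter} $l$, if the following hold over both $B$ and $B^{\rm op}$:
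\begin{enumerate}
\item $k$ has a resolution by finitely generated free modules,
\item $\Gamma_{\fm}$ has finite cohomological dimension, and
\item $\uExt^2(k,B) \cong k(l)$, and $\uExt^i(k,B)=0$ for $i \neq 2$.
\end{enumerate}
\end{definition}
Conditions (1) and (2) are the hypotheses of the local duality theorem \cite[Theorem 5.1]{VdB}.

\begin{example} \label{ex.curves}
Noetherian Artin--Schelter Gorenstein algebras of injective dimension two are Gorenstein curves \cite{YZ}, as are the regular algebras of \cite{Zh}. So is $B=A/(g)$, where $A$ is regular of dimension three, of any growth, and $g$ is a regular normal element of degree $e>0$. Indeed, (1) and (3) follow by change of rings. Condition (2) holds because $\Tor_1^A(A/A_{\geq r},B)$ lives in degrees $[r,r+e)$, so that local cohomology over $A$ and over $B$ agree. For Polishchuk's algebras, see Lemma \ref{lemma.criterion}.
\end{example}

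Until the end of Section \ref{sec.pure}, $B$ denotes a Gorenstein curve. We fix an integer $w>|l|$ such that $\Tor_q(k,k)$ lives in degrees less than $w$ for all $q \leq 6$. In particular, $B$ is generated in degrees less than $w$. All of our statements apply equally to $B^{\rm op}$. The second part of the next lemma adapts J{\o}rgensen's work on regularity \cite{Jo}.

\begin{lemma} \label{lemma.duality}
Let $M$ be any graded module.
\begin{enumerate}
\item There are natural isomorphisms $(H^i_{\fm}(M)_n)^* \cong \uExt^{2-i}(M,B)_{-l-n}$ for all $i$ and $n$.
\item If $H^i_{\fm}(M)_n=0$ for all $i$ and all $n \geq r$, then $\Tor_p(M,k)_n=0$ for $p \leq 4$ and $n \geq r+w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Definition \ref{def.curve}(3), $\uExt^i(-,B)$ vanishes on finite-dimensional modules for $i \neq 2$ and is exact on them for $i=2$. Hence $R\Gamma_{\fm}(B)=\Omega[-2]$, where $\Omega$ is a bimodule with the Hilbert function of $B'(l)$. By Definition \ref{def.curve}(1), $R\uHom(k,-)$ commutes with the colimit defining $\Omega$. On the left this gives
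$$
R\uHom_{B^{\rm op}}(k,R\Gamma_{\fm}B) \cong R\Gamma_{\fm}R\uHom_{B^{\rm op}}(k,B) \cong k(l)[-2].
$$
On the right it gives
\begin{equation} \label{eqn.socle}
R\uHom_B(k,R\Gamma_{\fm}B) \cong R\uHom_B(k,B),
\end{equation}
because for $i>0$ the space $\Tor_i(k,B/B_{\geq r})$ is finite-dimensional and lives in degrees at least $r$. So $\Omega$ has a one-dimensional socle on each side. Since $\Omega$ is bounded above, it embeds in $B'(l)$ on each side, and these embeddings are isomorphisms by a dimension count.

The natural map $M \otimes^L \Omega[-2] \to R\Gamma_{\fm}(M)$ is an isomorphism for free $M$ by Definition \ref{def.curve}(1), and hence for all $M$ by Definition \ref{def.curve}(2). Taking graded duals proves (1).

Next, $(\Omega \otimes^L k)' \cong R\uHom_{B^{\rm op}}(k,B(-l)) \cong k[-2]$, so that $\Omega[-2] \otimes^L k \cong k$. Therefore $M \otimes^L k \cong R\Gamma_{\fm}(M) \otimes^L k$. It follows that $\Tor_p(M,k)$ is filtered by subquotients of the spaces $\Tor_{p+i}(H^i_{\fm}(M),k)$ with $0 \leq i \leq 2$. Now (2) follows from the choice of $w$.
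\end{proof}

\begin{theorem} \label{thm.coherent}
Every Gorenstein curve is left and right graded coherent.
\end{theorem}

\begin{proof}
Let $0 \to K \to F_1 \to F_0 \to M \to 0$ be exact, with $F_0$ and $F_1$ finitely generated and free. We must show that $K$ is finitely generated. As $H^0_{\fm}$ and $H^1_{\fm}$ vanish on free modules, they vanish on $K$, and there is an exact sequence
$$
0 \to H^0_{\fm}(M) \to H^2_{\fm}(K) \to H^2_{\fm}(F_1).
$$
By Lemma \ref{lemma.duality}(1), the left module $K^{\vee}$ is therefore finite-dimensional in each degree.

We claim that $K^{\vee}$ is bounded below. For $m \geq 1$, let $N^m \subset K^{\vee}$ be the submodule generated by the elements of degree at most $-m$. Every element of $N^m$ vanishes on $K_{<m}$, so $\bigcap_m N^m=0$. The $N^m$ form a descending chain, and this chain stabilizes in degrees $0, \ldots, w-1$. Thus some $N^m$ is zero in those degrees. Since $N^m$ is generated in negative degrees and $B$ is generated in degrees less than $w$, it is zero in all nonnegative degrees. So for homogeneous $\psi \in N^m$ and $v \in K$, the left ideal $B\psi(v)$ is finite-dimensional, and hence zero. Thus $N^m=0$, proving the claim.

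By Lemma \ref{lemma.duality}(1), $H^2_{\fm}(K)$ is bounded above. By Lemma \ref{lemma.duality}(2), so is $\Tor_0(K,k)$, and the result follows.
\end{proof}

For $X=\pi M$ in $\proj B$, we put $H^i(X(n)):=\Ext^i(\cO,X(n))$ and write $h^i(X(n))$ for its dimension. Over any coherent algebra we have
\begin{equation} \label{eqn.colim}
H^i(X(n)) \cong \varinjlim_r \uExt^i(B_{\geq r},M)_n
\end{equation}
(see \cite[Section 4]{BV}). Thus $H^i(X(n)) \cong H^{i+1}_{\fm}(M)_n$ for $i \geq 1$, and the sequence
$$
0 \to H^0_{\fm}(M)_n \to M_n \to H^0(X(n)) \to H^1_{\fm}(M)_n \to 0
$$
is exact. By Theorem \ref{thm.coherent}, the left modules $\uExt^i(M,B)$ are finitely presented. It now follows from Lemma \ref{lemma.duality} that all of these spaces are finite-dimensional, that $H^i(X(n))=0$ for $i \geq 2$, and that $H^i_{\fm}(M)_n=0$ for $n \gg 0$. Since $H^0_{\fm}(B)=H^1_{\fm}(B)=0$, we also obtain Serre duality:
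\begin{equation} \label{eqn.serre}
H^1(X(n))^* \cong \Hom(X,\cO(-l-n)).
\end{equation}
We define $\chi_X \colon \mathbb{Z} \to \mathbb{Z}$ by $\chi_X(n):=h^0(X(n))-h^1(X(n))$. It is additive in $X$, and
\begin{equation} \label{eqn.chi}
\chi_X(n)=\dim M_n-\sum_{i=0}^{2}(-1)^i\dim \uExt^i(M,B)_{-l-n}.
\end{equation}

\section{Rationality of Hilbert series}
Let $\Lambda$ be the group of functions generated by the $\chi_X$. In this section we prove that $\Lambda$ is finitely generated.

\subsection{Preliminaries and notation}
We have no notion of slope yet, so we compare objects with the twists of $\cO$. Define full subcategories of $\proj B$ by
\begin{align*}
\sT_j &:= \{X : \Hom(X,\cO(-i))=0 \text{ for all } i \geq j\},\\
\sF_j &:= \{X : \Hom(\cO(-i),X)=0 \text{ for all } i<j\},
\end{align*}
and put $\sW_{a,b}:=\sF_a \cap \sT_b$. By (\ref{eqn.serre}), $X \in \sT_j$ if and only if $H^1(X(n))=0$ for all $n \geq j-l$. The $\sT_j$ increase with $j$, exhaust $\proj B$, and are closed under quotients and extensions. The $\sF_j$ decrease with $j$ and are closed under subobjects and extensions. Note that $\cO(-j) \in \sW_{j,j+1}$. We say $X$ is {\it torsion} if it lies in every $\sT_j$, and a {\it bundle} if it lies in some $\sF_j$. Finally, we put
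$$
s^+_j(X):=\sum_{j-l \leq n<j-l+w}\chi_X(n), \qquad s^-_j(X):=-\sum_{j-w \leq n<j}\chi_X(n).
$$
The semicontinuity argument in the next proof is of the kind used in \cite[Chapter 6]{PP} and \cite{Pi2}.

\begin{lemma} \label{lemma.bounded}
Fix integers $j$ and $N$.
\begin{enumerate}
\item The function $s^+_j$ is positive on nonzero objects of $\sT_j$, and the objects $X \in \sT_j$ with $s^+_j(X) \leq N$ have only finitely many functions $\chi_X$.
\item The same is true of $s^-_j$ on $\sF_j$.
\item Every $X \in \sT_j$ fits in an exact sequence $0 \to K \to F \to X \to 0$, where $F$ is a finite sum of objects $\cO(-i)$ with $j-w<i<j+2w$, and $K \in \sW_{j-w,j+2w}$.
\item For every bundle $X$ there is a bundle $X^{\vee}$ in $\proj B^{\rm op}$ such that $h^i(X^{\vee}(n))=h^{1-i}(X(-l-n))$ for all $i$ and $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $X \in \sT_j$. Put $r:=j-l$ and $M:=\bigoplus_{n \geq r}H^0(X(n))$. Then $\pi M=X$, and the local cohomology of $M$ lives in degrees less than $r$. By Lemma \ref{lemma.duality}(2), $\Tor_p(M,k)$ lives in degrees $[r,r+w)$ for $p \leq 4$. Computing it with the minimal resolution of $k$, we find that its dimension is at most $s_j^+(X)\dim \Tor_p(k,k)$. The case $p=0$ shows that $s^+_j(X)>0$ if $X \neq 0$.

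To prove (3), let $F$ be the image under $\pi$ of a minimal free cover of $M$. Then $F \in \sW_{j-w,j+2w}$, and $H^0(F(n)) \to H^0(X(n))$ is onto for $n \geq r$. So the kernel lies in $\sW_{j-w,j+2w}$ as well.

We return to (1). If $s^+_j(X) \leq N$, there are finitely many possibilities for the terms $F_0, \ldots, F_4$ of the minimal resolution of $M$. Fix them, and consider the affine variety of complexes
$$
F_4 \xrightarrow{d_4} F_3 \xrightarrow{d_3} F_2 \xrightarrow{d_2} F_1 \xrightarrow{d_1} F_0.
$$
Let $\mathcal{V}$ be the subset of those which are exact at $F_1$, $F_2$ and $F_3$, with the induced Zariski topology. In each degree, the ranks of $d_1$ and $d_2$ are lower semicontinuous on $\mathcal{V}$ and have constant sum. So they are locally constant. The same holds for $d_3^{\vee}$ and $d_4^{\vee}$, because $\uExt^3(-,B)=0$. By (\ref{eqn.chi}), $\chi_X$ is determined by the ranks of $d_1$ and $d_3^{\vee}$ in the various degrees. It is therefore constant on connected components of $\mathcal{V}$, and the noetherian space $\mathcal{V}$ has only finitely many of these.

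For (4), let $M:=\bigoplus_{n \in \mathbb{Z}}H^0(X(n))$. This module is finitely presented and $H^0_{\fm}(M)=H^1_{\fm}(M)=0$, so $\uExt^i(M,B)=0$ for $i>0$. The dual of a minimal resolution of $M$ is thus an exact sequence $0 \to M^{\vee} \to F_0^{\vee} \to F_1^{\vee} \to \cdots$. Each of its modules of cycles is the kernel of a map of free modules. Hence it is killed by $H^0_{\fm}$ and $H^1_{\fm}$, and so by $\uExt^i(-,B)$ for $i>0$. Dualizing again gives $M^{\vee\vee} \cong M$. By Lemma \ref{lemma.duality}(1), we may take $X^{\vee}:=\pi M^{\vee}$.

Finally, if $X \in \sF_j$, then $X^{\vee} \in \sT_{1-j}$ and $s^-_j(X)=s^+_{1-j}(X^{\vee})$. So (2) follows from (1) for $B^{\rm op}$.
\end{proof}

\begin{lemma} \label{lemma.cut}
Every $X$ has a largest subobject $T_j$ lying in $\sT_j$, and $X/T_j \in \sF_j$. It also has a largest torsion subobject, and the quotient by it is a bundle.
\end{lemma}

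\begin{proof}
The function $s^+_j$ is bounded above on subobjects of $X$. By Lemma \ref{lemma.bounded}(1), it increases strictly along chains of subobjects in $\sT_j$. As $\sT_j$ is closed under finite sums of subobjects, $T_j$ exists, and $X/T_j$ has no nonzero subobject in $\sT_j$. For $i<j$, every quotient of $\cO(-i)$ is in $\sT_j$, so $X/T_j \in \sF_j$. The nonnegative integers $s^+_0(T_j)$, for $j \leq 0$, stabilize as $j \to -\infty$. Hence so do the $T_j$, and the second assertion follows.
\end{proof}

We refer to passing from $X$ to the pair $T_j$, $X/T_j$ as {\it cutting $X$ at $j$}. If $X \in \sW_{a,b}$, the two pieces lie in $\sW_{a,j}$ and $\sW_{j,b}$.

\subsection{Statement and proof of the finiteness theorem}

\begin{proposition} \label{prop.small}
There is a finite set $\Sigma \subset \Lambda$ such that every $X \in \sW_{0,4w}$ has a finite filtration whose factors $Y$ lie in $\sW_{-2w,6w}$ and satisfy $\chi_Y \in \Sigma$.
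\end{proposition}

\begin{proof}
We use induction on $s^+_{6w}(X)$. After cutting at $2w$, we may assume that $X$ is a nonzero object of $\sW_{2w,4w}$ or of $\sW_{0,2w}$. It suffices to write $X$ as an extension, in either order, of an object $X_1 \in \sW_{0,4w}$ and a nonzero $Y \in \sW_{-2w,6w}$, with $\chi_Y$ in a finite set independent of $X$.

First suppose $X \in \sW_{2w,4w}$. By Lemma \ref{lemma.bounded}(3), there is a nonzero map $\cO(-j) \to X$ with $3w<j<6w$. Its image $I$ lies in $\sT_{6w}$. Cutting $X/I$ at $0$ gives a subobject $T \in \sT_0$ and a quotient $X_1 \in \sW_{0,4w}$. Let $Y$ be the kernel of $X \to X_1$, so that
$$
0 \to I \to Y \to T \to 0
$$
is exact. Then $Y \in \sW_{2w,6w}$. For $w \leq n<2w$ we have $H^1(T(n))=0$, whence
$$
h^1(Y(n)) \leq h^1(I(n)) \leq h^1(\cO(n-j)).
$$
Thus $s^-_{2w}(Y)$ is bounded independently of $X$, and Lemma \ref{lemma.bounded}(2) applies.

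Now suppose $X \in \sW_{0,2w}$. Since $s^-_0(X)>0$, (\ref{eqn.serre}) provides a nonzero map $X \to \cO(-j)$ with $-2w<j<w$. Its image $J$ lies in $\sF_{-2w}$. Cutting its kernel at $4w$ gives a subobject $X_1 \in \sW_{0,4w}$ and a quotient $F \in \sF_{4w}$. Let $Y:=X/X_1$, so that
$$
0 \to F \to Y \to J \to 0
$$
is exact. Then $Y \in \sW_{-2w,2w}$. For $n<3w-l$ we have $H^0(F(n))=0$, whence
$$
h^0(Y(n)) \leq h^0(J(n)) \leq h^0(\cO(n-j)).
$$
Thus $s^+_{2w}(Y)$ is bounded independently of $X$, and Lemma \ref{lemma.bounded}(1) applies.
\end{proof}

We call a nonzero bundle $Y$ {\it small} if $\chi_Y \in \Sigma$. Cutting successively at $a+4w$, $a+8w, \ldots$, and twisting, we obtain the following.

\begin{corollary} \label{cor.small}
If $a \leq b$, every object of $\sW_{a,b}$ has a finite filtration with factors of the form $Y(-m)$, where $Y$ is small and $a \leq m \leq b$.
\end{corollary}

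\begin{theorem} \label{thm.rational}
The group $\Lambda$ is free of finite rank. Every finitely presented module has a rational Hilbert series, and $\lambda$ is an algebraic unit whose conjugates $z$ satisfy $\lambda^{-1} \leq |z| \leq \lambda$.
\end{theorem}

\begin{proof}
By Corollary \ref{cor.small}, the functions $\chi_X$ with $X \in \sW_{-w,2w}$ lie in a finitely generated group. By Lemma \ref{lemma.bounded}(3), this group contains $\chi_X$ for every $X \in \sT_0$. Applying this to $B^{\rm op}$ and using Lemma \ref{lemma.bounded}(4), we see that the $\chi_X$ with $X \in \sF_0$ also lie in a finitely generated group. Cutting at $0$ now proves the first assertion.

Translation of the argument is an automorphism of the lattice $\Lambda$. Hence
\begin{equation} \label{eqn.expand}
\chi_X(n)=\sum_{z}p_{X,z}(n)z^n \qquad (n \in \mathbb{Z}),
\end{equation}
where $z$ runs over its eigenvalues, which are algebraic units, and the $p_{X,z}$ are polynomials. Since $\chi_{\pi M}(n)=\dim M_n$ for $n \gg 0$, the series $h_M$ is rational.

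The set of $z$ with $p_{\cO,z} \neq 0$ is Galois stable. It is also stable under inversion, because $\chi_{\cO}(n)=\dim B_n-\dim B_{-l-n}=-\chi_{\cO}(-l-n)$. The largest modulus of its members is $\lambda$, and it contains $\lambda$ by Pringsheim's theorem. This proves the last assertion.
\end{proof}

We note for later use that, by (\ref{eqn.chi}), each $X$ admits a constant $C$ with
\begin{equation} \label{eqn.growth}
|\chi_X(n)| \leq C\sum_{|i| \leq C}\dim B_{|n|+i} \qquad (n \in \mathbb{Z}).
\end{equation}

\section{Curves of subexponential growth} \label{sec.noetherian}
In this section we show that the noetherian property is detected by the growth rate. Note that $\lambda \geq 1$, since $B$ has zero socle.

\begin{theorem} \label{thm.noetherian}
A Gorenstein curve is noetherian if and only if $\lambda=1$. In this case $\operatorname{GKdim}B=2$ and $B$ is not pure.
\end{theorem}

\begin{proof}
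Noetherian connected graded algebras grow subexponentially \cite{SZ}. Conversely, suppose $\lambda=1$. By (\ref{eqn.growth}), every $z$ which occurs in (\ref{eqn.expand}) has modulus one, as do its conjugates. So it is a root of unity, and each $\chi_X$ is a quasi-polynomial. The polynomial $P_X:=p_{X,1}$ is the average of its constituents. The coefficients of the $P_X$ are rational, with bounded denominators.

If $X \neq 0$, then $P_X$ has positive leading coefficient, and we put $\delta(X):=\deg P_X$. Looking at the sign of $\chi_X(n)$ for $n \ll 0$, we find that {\it $\delta(X)$ is odd for bundles and even for torsion objects}. We have $\delta(X) \leq \delta:=\delta(\cO)$ for all $X$.

We first construct a torsion object $E$ with $\delta(E)=\delta-1$. The objects with $\delta(X)<\delta$, together with $0$, form a Serre subcategory, and every object of the quotient category has finite length. Let $V$ be simple in the quotient. By Lemma \ref{lemma.bounded}(3), each $V(m)$ with $m \gg 0$ is a composition factor of $\bigoplus_{-w<i<2w}\cO(-i)$. So $V(m)$ and $V(m')$ are isomorphic in the quotient for some $m \neq m'$. The polynomial $P_V(t+m)-P_V(t+m')$ has degree $\delta-1$, and it is an integer combination of polynomials $P_X$ with $\delta(X)<\delta$. Thus some $X$ has $\delta(X)=\delta-1$. By parity, we may take $E$ to be its torsion subobject.

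Next we prove $\delta=1$. Suppose that $\delta \geq 3$, and choose $E$ as above so that the leading coefficient of $P_E$ is minimal. For each $m \geq 0$, Lemma \ref{lemma.bounded}(3) gives a map $\cO(-j) \to E(m)$, with $-w<j<2w$, whose image $I$ has $\delta(I)=\delta-1$. The cokernel is torsion, so by minimality and parity its polynomial has degree at most $\delta-3$. The kernel $K_m$ thus satisfies
$$
P_{K_m}(t)=P_{\cO}(t-j)-P_E(t+m)+(\text{terms of degree at most } \delta-3).
$$
As $m \to \infty$, the coefficients of $t^{\delta}$ and $t^{\delta-1}$ remain bounded, while that of $t^{\delta-2}$ tends to $-\infty$.

On the other hand, $K_m \in \sF_{-w}$. By Corollary \ref{cor.small}, $P_{K_m}(t)=\sum_i P_{Y_i}(t-m_i)$ with $Y_i$ small and $m_i \geq -w$. Each $\delta(Y_i)$ is either $\delta$ or at most $\delta-2$. The bound on the coefficient of $t^{\delta}$ bounds the number of $Y_i$ of the first kind. The bound on the coefficient of $t^{\delta-1}$ then bounds their twists $m_i$. Those of the second kind contribute nonnegatively to the coefficient of $t^{\delta-2}$. So that coefficient is bounded below, a contradiction.

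Hence $\delta=1$, so that $\operatorname{GKdim}B=2$, and $E$ is a nonzero object of rank zero. Now let $I_1 \subset I_2 \subset \cdots$ be finitely generated graded right ideals. The linear coefficients of the $P_{\pi I_i}$ stabilize, so we may assume each $\pi(I_i/I_1)$ has a constant polynomial. By parity, these objects are torsion. Since $s_0^+$ is bounded on subobjects of $\pi(B/I_1)$, the chain $\pi I_i$ stabilizes, say at $i=r$. Then each $I_i/I_r$, for $i \geq r$, lies in the finite-dimensional module $H^0_{\fm}(B/I_r)$. So the chain $I_i$ stabilizes, and $B$ is right noetherian. The left side is symmetric.
\end{proof}

\section{Pure curves and stability conditions} \label{sec.pure}
In this section $B$ is pure, so that $\lambda>1$ by Theorem \ref{thm.noetherian}. We build a central charge from the growth of $\chi_X$ at $+\infty$ and at $-\infty$.

\subsection{The central charge}
By Theorem \ref{thm.rational} and (\ref{eqn.growth}), the limits
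$$
y(X):=\lim_{t \to \lambda^{-1}}\frac{\sum_{n \geq 0}\chi_X(n)t^n}{h_B(t)}, \qquad x(X):=-\lim_{t \to \lambda^{-1}}\frac{\sum_{n \geq 0}\chi_X(-n)t^n}{h_B(t)}
$$
exist and define homomorphisms $\Lambda \to \mathbb{R}$. As $h_B$ has a pole at $\lambda^{-1}$,
\begin{equation} \label{eqn.scale}
x(X(1))=\lambda^{-1}x(X), \qquad y(X(1))=\lambda y(X).
\end{equation}
The number $y(X)$ is the rank of $X$, so it is positive if $X \neq 0$. If $X$ is torsion, then $x(X) \leq 0$. If $X$ is a nonzero bundle, then Lemma \ref{lemma.bounded}(4) gives
\begin{equation} \label{eqn.swap}
x(X)=\lambda^{-l}y(X^{\vee})>0, \qquad x(X^{\vee})=\lambda^{-l}y(X).
\end{equation}
For general $X$, with torsion subobject $T$, we put $x^-(X):=-x(T)$ and $x^+(X):=x(X/T)$. These nonnegative numbers measure the growth of $h^0(X(-n))$ and of $h^1(X(-n))$, respectively. Consequently $x^-$ does not increase on passing to a subobject, and $x^+$ does not increase on passing to a quotient. We fix a norm on $\Lambda \otimes \mathbb{R}$.

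\begin{proposition} \label{prop.estimate}
There is a constant $C$ such that, for all $X$,
$$
\|\chi_X\| \leq C\bigl(x^+(X)+x^-(X)+y(X)\bigr).
$$
\end{proposition}

\begin{proof}
Put $\eta:=y-x$. By (\ref{eqn.scale}) and (\ref{eqn.swap}), there is a $b>0$ such that, for every small $Y$, the number $\eta(Y(-m))$ is positive when $m \leq -b$ and negative when $m \geq b$. By Lemma \ref{lemma.cut} and Corollary \ref{cor.small}, $\eta$ is positive on nonzero objects of $\sT_{-b}$ and negative on nonzero objects of $\sF_b$. Put $c:=b+2w$. Corollary \ref{cor.small} also gives a constant $C_1$ with
\begin{equation} \label{eqn.window}
\|\chi_W\| \leq -C_1\eta(W) \qquad (W \in \sW_{b,c}).
\end{equation}

We first treat $X \in \sT_{-c}$. Take $0 \to K \to F \to X \to 0$ as in Lemma \ref{lemma.bounded}(3). Thus $F=\bigoplus_{i=1}^{N}\cO(-j_i)$ with $-c-w<j_i<-b$, and $K \in \sT_{-b} \subset \sT_c$. Let $F_i$ be the sum of the first $i$ summands, and let $K_i$ be the largest subobject of $K \cap F_i$ lying in $\sT_c$. Then $0=K_0 \subset \cdots \subset K_N=K$. Setting $L_i:=K_i/K_{i-1}$, we have
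$$
\chi_X=\sum_{i=1}^{N}u_i, \qquad \text{where } u_i:=\chi_{\cO(-j_i)}-\chi_{L_i}.
$$
Consider the natural map $L_i \to F_i/F_{i-1}=\cO(-j_i)$. Its cokernel lies in $\sT_{-b}$. Its kernel embeds in $(K \cap F_{i-1})/K_{i-1}$, so it lies in $\sF_c$. Hence $\eta(u_i)>0$ unless $u_i=0$, and $h^0(L_i(n)) \leq h^0(\cO(n-j_i))$ for $n<c$.

Cut $L_i$ at $b$, obtaining $T_i \in \sT_b$ and $W_i \in \sW_{b,c}$. Since $b-l+w \leq c$, the last inequality bounds $s^+_b(T_i)$. So $u_i+\chi_{W_i}$ lies in a finite set independent of $X$. Together with (\ref{eqn.window}), this yields a constant $C_2$ with
$$
\|u_i\| \leq C_2+C_1\eta(u_i).
$$
In particular, as $X$ varies, only finitely many of the lattice vectors $u_i$ satisfy $\eta(u_i) \leq 1$. So there is an $\epsilon>0$ such that $\eta(u_i) \geq \epsilon$ whenever $u_i \neq 0$. Then $\|u_i\| \leq (C_1+C_2/\epsilon)\eta(u_i)$, and summing over $i$ proves the proposition on $\sT_{-c}$. This includes all torsion objects.

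It remains to treat bundles. Enlarge $c$ so that the estimate also holds on $\sT_{-c}$ over $B^{\rm op}$. Cutting a bundle at $-c$ and then at $c+1$ filters it by bundles $V_1 \in \sT_{-c}$, $V_2 \in \sW_{-c,c+1}$ and $V_3 \in \sF_{c+1}$. Since $x$ and $y$ are additive, it suffices to prove the estimate for each piece. We have done so for $V_1$. For $V_2$ it follows from Corollary \ref{cor.small}. For $V_3$ it follows from the estimate for $V_3^{\vee} \in \sT_{-c}$, by Lemma \ref{lemma.bounded}(4) and (\ref{eqn.swap}).
\end{proof}

\subsection{The stability condition}
Put $Z:=x+iy$. For $X \neq 0$, define the {\it phase} $\phi(X) \in (0,1)$ by $Z(X) \in \mathbb{R}_{>0}e^{i\pi\phi(X)}$. As usual, $X$ is {\it semistable} if no nonzero subobject has larger phase. The {\it support property} asks that $\|\chi_X\|/|Z(X)|$ be bounded on semistable objects.

\begin{theorem} \label{thm.stability}
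The pair $(Z,\proj B)$ is a stability condition on $D^b(\proj B)$ with the support property. The degree shift preserves the heart and acts on $Z$ by $\operatorname{diag}(\lambda^{-1},\lambda)$.
\end{theorem}

\begin{proof}
Torsion objects have phase at least $1/2$, and bundles have phase less than $1/2$. So a semistable object is either torsion or a bundle, and the support property follows from Proposition \ref{prop.estimate}. The last assertion is (\ref{eqn.scale}).

By \cite[Proposition 5.3]{Br}, it remains to construct Harder--Narasimhan filtrations; compare \cite{Ba}. If $X_1 \subset X$ and $\phi(X_1) \geq \phi(X)$, then
$$
y(X_1) \leq y(X), \qquad x^-(X_1) \leq x^-(X), \qquad x(X_1) \leq \max(0,x(X)).
$$
By Proposition \ref{prop.estimate}, such subobjects have finitely many classes in $\Lambda$. Choose $X_1$ of maximal phase and, subject to this, of maximal rank. Then $X_1$ is semistable, and all nonzero subobjects of $X/X_1$ have smaller phase. Repeating this with $X/X_1$ gives a chain $X_1 \subset X_2 \subset \cdots$ with semistable factors of decreasing phase. Each $X_i$ has phase at least $\phi(X)$, and the ranks increase strictly. So the chain reaches $X$ after finitely many steps.
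\end{proof}

\begin{corollary} \label{cor.tilt}
The category $\proj B$ is the tilt, at a torsion pair, of a noetherian heart in $D^b(\proj B)$.
\end{corollary}

\begin{proof}
By the deformation theorem \cite{Br}, \cite{Ba}, there is a stability condition with central charge $\Lambda \to \mathbb{Q}+i\mathbb{Q}$ whose slicing $\mathcal{P}$ is at distance less than $1/2$ from that of Theorem \ref{thm.stability}. The heart $\sA:=\mathcal{P}(-1/2,1/2]$ is noetherian by \cite[Proposition 5.0.1]{AP}. Since $\proj B \subset \mathcal{P}(-1/2,3/2]$, it is a tilt of $\sA$.
\end{proof}

\subsection{Algebras containing a pure curve as a divisor}
In view of Example \ref{ex.curves}, the next result bears on regular algebras of dimension three and exponential growth. For $\mathbb{Z}$-algebras of this kind built from elliptic helices, see \cite{CN2}.

\begin{corollary} \label{cor.lift}
Let $A$ be connected graded, and let $g \in A$ be a regular normal element of degree $e>0$. If $B=A/(g)$ is a pure Gorenstein curve, then $A$ is graded coherent.
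\end{corollary}

\begin{proof}
Let $f \colon F_1 \to F_0$ be a map of finitely generated free $A$-modules, and write $\bar{F}_i:=F_i/F_ig$. For $n \geq 0$, let $G_n:=f^{-1}(F_0g^n)$, and define $f_n \colon G_n \to F_0$ by $f(v)=f_n(v)g^n$. Let $U_n \subset \bar{F}_1$ and $N_n \subset \bar{F}_0$ be the images of $G_n$ and $f_n(G_n)$, and put $N_{-1}:=0$. Since $f_n(vg)=f_{n-1}(v)$, the map $f_n$ induces an exact sequence
$$
0 \to U_{n+1}(ne) \to U_n(ne) \to \bar{F}_0/N_{n-1} \to \bar{F}_0/N_n \to 0.
$$
The middle map is linear only up to a graded automorphism of $B$, but this affects neither finite presentation nor the dimensions of cohomology groups. By induction, all four terms are finitely presented $B$-modules.

Let $V_n:=\pi U_n(ne)$, $Q_n:=\pi(\bar{F}_0/N_{n-1})$ and $I_n:=\pi(N_n/N_{n-1})$. The $V_n$ are bundles, so by (\ref{eqn.scale}),
$$
x(V_{n+1}) \leq \lambda^{e}x(V_{n+1})=x(V_n)-x(I_n), \qquad x(Q_{n+1})=x(Q_n)-x(I_n).
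$$
Thus $x(V_n)-x(Q_n)$ does not increase with $n$. As $x^+(Q_n) \leq x^+(Q_0)$, the sum $x(V_n)+x^-(Q_n)$ is bounded. Now $x^+(I_n) \leq x(V_n)$ and $x^-(I_n) \leq x^-(Q_n)$, while $\sum_n y(I_n) \leq y(Q_0)$. By Proposition \ref{prop.estimate}, the $I_n$ have finitely many classes. Their ranks tend to zero, so $I_n=0$ for $n \gg 0$.

Since $H^0_{\fm}$ of a finitely presented module is finite-dimensional, the chain $N_n$ stabilizes. Hence so does the chain $U_n$. Let $K:=\ker f$. In any fixed degree $G_n=K$ for $n \gg 0$, so the stable value of $U_n$ is $K/(K \cap F_1g)=K/Kg$. By Nakayama's lemma, $K$ is finitely generated.
\end{proof}

\section{Gorenstein curves from pseudo-Anosov homeomorphisms}
In this section we prove Theorem \ref{intro.C}.

\subsection{Coordinate rings of ample sequences}
Let $\sA$ be a $k$-linear abelian category with an autoequivalence $\Phi$. Let $\cO$ be an object such that $\operatorname{End}\cO=k$ and all spaces $\Hom(\cO,X)$ are finite-dimensional. The sequence $(\Phi^n\cO)_{n \in \mathbb{Z}}$ is ample, in the sense of \cite{Po1}, provided that for every $X \in \sA$,
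\begin{equation} \label{eqn.ample}
\Ext^1(\cO,\Phi^mX)=0 \text{ and } \Phi^mX \text{ is a quotient of some } \cO^{N}, \quad \text{for all } m \gg 0.
\end{equation}
For an ample sequence, the algebra $B:=\bigoplus_{n \geq 0}\Hom(\Phi^{-n}\cO,\cO)$ is finitely generated and right coherent, and $\sA \simeq \proj B$ \cite[Proposition 2.3, Theorem 2.4]{Po1}.

\begin{lemma} \label{lemma.criterion}
Suppose that $\sA$ is the heart of a bounded $t$-structure on a triangulated category $\sD$, and that $(\Phi^n\cO)$ is ample. Suppose also that $\Hom(\cO,\Phi^n\cO)=0$ for $n<0$, and that $\Hom(X,\cO[1]) \cong \Hom(\cO,X)^*$ naturally in $X \in \sD$. Then $B$ satisfies the conditions of Definition \ref{def.curve} for right modules, with $l=0$.
\end{lemma}

\begin{proof}
Condition (1) follows from coherence. For $X \in \sA$, the group $\Ext^2_{\sA}(\cO,X)$ embeds in $\Hom(\cO,X[2]) \cong \Hom(X,\cO[-1])^*=0$. So $\Ext^i_{\sA}(\cO,-)=0$ for $i \geq 2$. By (\ref{eqn.colim}), $H^i_{\fm}$ vanishes on finitely presented modules for $i \geq 3$. It commutes with filtered colimits, so (2) holds. Since $B=\bigoplus_{n \in \mathbb{Z}}\Hom(\Phi^{-n}\cO,\cO)$, we have $H^0_{\fm}(B)=H^1_{\fm}(B)=0$. Moreover,
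$$
H^2_{\fm}(B)=\bigoplus_n\Hom(\Phi^{-n}\cO,\cO[1]) \cong \bigoplus_n\Hom(\cO,\Phi^{-n}\cO)^* \cong B'
$$
as right modules. Now (3) follows from (\ref{eqn.socle}), whose proof used only (1).
\end{proof}

\subsection{Flat surfaces and their Fukaya categories} \label{sub.flat}
Let $f$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed connected oriented surface $S$ with marked points. From now on, $\lambda$ denotes its stretch factor. Let $P \subset S$ be a nonempty finite invariant set which contains the marked points and the singularities of the invariant foliations. These foliations make $S$ a half-translation surface on which $f$ is affine, with derivative $\pm\operatorname{diag}(\lambda^{-1},\lambda)$. By a {\it finite geodesic} we mean a saddle connection between points of $P$, or a closed geodesic in $S \setminus P$. We use the following three known results.

\begin{enumerate}
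\item[(F1)] There are finitely many saddle connections and maximal cylinders of bounded length. In a direction with no saddle connections, every infinite half-leaf is dense \cite{MT}. The directions of closed geodesics are dense \cite{Ma}.

\item[(F2)] Let $\sD$ be the wrapped Fukaya category of $S \setminus P$, graded by the horizontal foliation. It has a locally finite stability condition whose stable objects of phase $\phi$ are the graded finite geodesics of angle $\pi\phi$, equipped with local systems of rank one. Such an object has central charge $Z=x+iy$ equal to its length times $e^{i\pi\phi}$. The construction is natural for maps of graded surfaces \cite[Sections 3--5]{HKK}.

\item[(F3)] If $L \in \sD$ is a closed geodesic, then $\Hom^*(L,X)$ is the Floer cohomology of a compact curve (see \cite[Section 3]{HKK} and \cite[Section 4]{AuS}). Thus it is finite-dimensional, and Poincar\'e duality gives $\Hom(X,L[1]) \cong \Hom(L,X)^*$ naturally in $X$. If $X$ is stable and $0<\phi(X)-\phi(L)<1$, then every crossing of $L$ and $X$ has index zero \cite[Section 2.2]{HKK}. So $\Hom^*(L,X)$ is concentrated in degree zero, and its dimension is the number of crossings.
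\end{enumerate}

No finite geodesic is horizontal or vertical, since its images under powers of $f$ would become arbitrarily short. Let $\sA$ be the heart consisting of objects with phases in $(0,1]$. Then $y$ is positive on nonzero objects of $\sA$. We lift $f$ to the graded map which fixes the phases $0$ and $1/2$, and let $\Phi$ be the induced autoequivalence of $\sD$. It preserves $\sA$ and the class of stable objects. It multiplies $x$ by $\lambda^{-1}$ and $y$ by $\lambda$. By the {\it stable factors} of an object we mean the Jordan--H\"older factors of its Harder--Narasimhan factors.

\begin{lemma} \label{lemma.cross}
Let $\gamma_n$ be finite geodesics whose lengths tend to infinity and whose directions tend to a direction with no saddle connections. Then any fixed finite geodesic $\alpha$ is crossed by $\gamma_n$ for all $n \gg 0$.
\end{lemma}

\begin{proof}
Parametrize the $\gamma_n$ by arc length. Any subsequence has a further subsequence which converges, uniformly on compact intervals, to a path in the limiting direction. This path meets $P$ at most once, so it contains an infinite half-leaf. The half-leaf is dense and $\alpha$ is not parallel to it, so it crosses the interior of $\alpha$ transversally. The same is then true of almost all terms of the subsequence.
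\end{proof}

\subsection{Ampleness of long closed geodesics}

\begin{lemma} \label{lemma.generators}
There is a class $\sG$ of stable objects of $\sA$, with finitely many central charges and with phases greater than $1/3$, having the following property. For every $X \in \sA$ and all $m \gg 0$, the object $\Phi^mX$ has a finite filtration in $\sA$ with factors in $\sG$.
\end{lemma}

\begin{proof}
Choose closed geodesics $L,L' \in \sA$ with $\phi(L)<1/2<\phi(L')$, and let $C:=\max(x(L),-x(L'))$. Call a stable object of $\sA$ {\it narrow} if $|x| \leq C$. By Lemma \ref{lemma.cross}, there is an $R>\max(y(L),y(L'))$ such that every narrow $X$ with $y(X)>R$ satisfies $\phi(L)<\phi(X)<\phi(L')$ and crosses both $L$ and $L'$. By (F3), there are then nonzero maps $L \to X$ and $X \to L'$. We claim that such an $X$ has a filtration by narrow objects with smaller $y$.

Suppose first that $x(X) \geq 0$, and let $I$ be the image of a nonzero map $L \to X$. Since $y(I) \leq y(L)$, it is a proper subobject. The stable factors of $I$ have phases in $[\phi(L),\phi(X)]$. So their $x$-coordinates are nonnegative, with sum at most $x(L)$, and they are narrow. Put $\kappa:=x(X)/y(X) \geq 0$ and $u:=x-\kappa y$. Then $u(X/I)=-u(I) \geq -C$. Each stable factor $Y$ of $X/I$ has phase at least $\phi(X)$, which means that $u(Y) \leq 0$. Hence $-C \leq u(Y) \leq 0$, and
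$$
-C \leq u(Y)+\kappa y(Y)=x(Y) \leq \kappa y(X) \leq C.
$$
So $Y$ is narrow too, and the claim holds. If $x(X)<0$, we argue in the same way with the image and the kernel of a nonzero map $X \to L'$, reversing the signs of $x$ and the inequalities between phases.

By (F1), $y$ takes finitely many values below any given bound on narrow objects. By induction, every narrow object is filtered by members of the class $\sG_0$ of narrow objects with $y \leq R$. For any $X \in \sA$, the stable factors of $\Phi^mX$ are narrow once $m \gg 0$. Finally, the phases of $\Phi^r\sG_0$ tend to $1/2$ as $r \to \infty$, so we may take $\sG:=\Phi^r\sG_0$ with $r$ large.
\end{proof}

\begin{proposition} \label{prop.ample}
Let $\phi_0 \in (0,1/3)$ be such that there is no saddle connection of angle $\pi\phi_0$. Let $\cO_n \in \sA$ be closed geodesics whose phases tend to $\phi_0$. Then (\ref{eqn.ample}) holds for $\cO=\cO_n$, for all $n \gg 0$.
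\end{proposition}

\begin{proof}
By (F1), the lengths of the $\cO_n$ tend to infinity. So we may assume that $\phi_0/2<\phi(\cO)<1/3$ and that $y(\cO)>y(G)$ for all $G \in \sG$. By (F3), $\Ext^1(\cO,G)=0$ for $G \in \sG$. The objects which are generated by $\cO$ and killed by $\Ext^1(\cO,-)$ are closed under extensions. By Lemma \ref{lemma.generators}, it therefore suffices to prove that every $G \in \sG$ is generated by $\cO$.

Let $I$ and $Y$ be the image and the cokernel of the evaluation map $\Hom(\cO,G) \otimes \cO \to G$. Since $\operatorname{End}\cO=k$, a nonzero map $I \to \cO$ would be an epimorphism. This is impossible, as $y(I)<y(\cO)$. Hence $\Ext^1(\cO,I) \cong \Hom(I,\cO)^*=0$. Since $\Hom(\cO,I)=\Hom(\cO,G)$, it follows that
\begin{equation} \label{eqn.nohom}
\Hom(\cO,Y)=0.
\end{equation}

The stable factors of $I$ have phases greater than $\phi_0/2$, so $x(I) \leq y(G)\cot(\pi\phi_0/2)$. Thus $x(Y)$ is bounded below independently of $n$ and $G$. The stable factors of $Y$ have phases greater than $1/3$, and their $y$-coordinates have sum at most $y(G)$. It follows that their lengths are bounded independently of $n$ and $G$. They therefore lie on a fixed finite collection of saddle connections and cylinders. By Lemma \ref{lemma.cross}, $\cO_n$ crosses all of these for $n \gg 0$. If $Y$ were nonzero, (F3) would give a nonzero map from $\cO$ to a stable subobject of $Y$, contradicting (\ref{eqn.nohom}).
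\end{proof}

\begin{theorem} \label{thm.pA}
There is a closed geodesic $\cO \in \sA$ such that
$$
B=\bigoplus_{n \geq 0}\Hom(\cO,\Phi^n\cO)
$$
is a pure Gorenstein curve with Gorenstein parameter zero and growth rate $\lambda$, and $\proj B \simeq \sA$.
\end{theorem}

\begin{proof}
There are only countably many saddle connections. So, by (F1), we may choose $\phi_0 \in (1/6,1/3)$ and a sequence $\cO_n$ as in Proposition \ref{prop.ample}. Let $\cO:=\cO_n$ with $n$ large. For $m<0$, the stable object $\Phi^m\cO$ has smaller phase than $\cO$, so $\Hom(\cO,\Phi^m\cO)=0$. Thus $\proj B \simeq \sA$, and by Lemma \ref{lemma.criterion}, $B$ satisfies the conditions of Definition \ref{def.curve} on the right.

Now give $\sD^{\rm op}$ the stability condition in which the phase $\phi$ is replaced by $1/2-\phi$, so that $x$ and $y$ are interchanged, and replace $\Phi$ by $\Phi^{-1}$. The statements in (F3) are preserved, by duality, and $1/2-\phi_0$ lies in $(1/6,1/3)$. So Lemma \ref{lemma.generators} and Proposition \ref{prop.ample} apply to $\sD^{\rm op}$, with the same sequence $\cO_n$. The coordinate ring which results is $B^{\rm op}$. Hence, for $n$ large, $B$ is a Gorenstein curve.

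Finally, let $X \in \sA$ be nonzero. For $m \gg 0$, filter $\Phi^mX$ by objects $G_1, \ldots, G_N$ of $\sG$. Then
$$
\lambda^my(X)=\sum_i y(G_i), \qquad \dim\Hom(\cO,\Phi^mX)=\sum_i\dim\Hom(\cO,G_i).
$$
On $\sG$, both $y$ and $\dim\Hom(\cO,-)$ take finitely many values, all positive. So $\lambda^{-m}\dim\Hom(\cO,\Phi^mX)$ lies between two positive constants for $m \gg 0$. This shows that $B$ has growth rate $\lambda$ and that $X$ has positive rank. The same argument applies to $B^{\rm op}$, so $B$ is pure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} D. Abramovich and A. Polishchuk, Sheaves of $t$-structures and valuative criteria for stable complexes, {\it J. Reine Angew. Math.} {\bf 590} (2006), 89--130.

\bibitem{AS} M. Artin and J. T. Stafford, Noncommutative graded domains with quadratic growth, {\it Invent. Math.} {\bf 122} (1995), 231--276.

\bibitem{ATV} M. Artin, J. Tate and M. Van den Bergh, Some algebras associated to automorphisms of elliptic curves, {\it The Grothendieck Festschrift, Vol. I}, Birkh\"auser, 1990, 33--85.

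\bibitem{AuS} D. Auroux and I. Smith, Fukaya categories of surfaces, spherical objects, and mapping class groups, arXiv:2006.09689.

\bibitem{Ba} A. Bayer, A short proof of the deformation property of Bridgeland stability conditions, {\it Math. Ann.} {\bf 375} (2019), 1597--1613.

\bibitem{BV} A. Bondal and M. Van den Bergh, Generators and representability of functors in commutative and noncommutative geometry, {\it Mosc. Math. J.} {\bf 3} (2003), 1--36.

\bibitem{Br} T. Bridgeland, Stability conditions on triangulated categories, {\it Ann. of Math.} {\bf 166} (2007), 317--345.

\bibitem{CN} D. Chan and A. Nyman, Two-periodic elliptic helices: classification and geometry, arXiv preprint, 2025.

\bibitem{CN2} D. Chan and A. Nyman, Three-periodic helices on elliptic curves and their associated regular algebras, arXiv:2604.21900.

\bibitem{DHKK} G. Dimitrov, F. Haiden, L. Katzarkov and M. Kontsevich, Dynamical systems and categories, {\it Contemp. Math.} {\bf 621} (2014), 133--170.

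\bibitem{Ge} V. G\'elinas, Contributions to the stable derived categories of Gorenstein rings, arXiv:2610.32074.

\bibitem{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, Flat surfaces and stability structures, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 126} (2017), 247--318.

\bibitem{Jo} P. J{\o}rgensen, Linear free resolutions over non-commutative algebras, {\it Compos. Math.} {\bf 140} (2004), 1053--1058.

\bibitem{Ma} H. Masur, Closed trajectories for quadratic differentials with an application to billiards, {\it Duke Math. J.} {\bf 53} (1986), 307--314.

\bibitem{MT} H. Masur and S. Tabachnikov, Rational billiards and flat structures, {\it Handbook of dynamical systems, Vol. 1A}, North-Holland, 2002, 1015--1089.

\bibitem{Mi} H. Minamoto, Ampleness of two-sided tilting complexes, {\it Int. Math. Res. Not.} (2012), 67--101.

\bibitem{Pi1} D. Piontkovski, Coherent algebras and noncommutative projective lines, {\it J. Algebra} {\bf 319} (2008), 3280--3290.

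\bibitem{Pi2} D. Piontkovski, Sets of Hilbert series and their applications, arXiv:math/0502149.

\bibitem{Po1} A. Polishchuk, Noncommutative Proj and coherent algebras, {\it Math. Res. Lett.} {\bf 12} (2005), 63--74.

\bibitem{Po2} A. Polishchuk, Noncommutative two-tori with real multiplication as noncommutative projective varieties, {\it J. Geom. Phys.} {\bf 50} (2004), 162--187.

\bibitem{PP} A. Polishchuk and L. Positselski, {\it Quadratic algebras}, University Lecture Series {\bf 37}, Amer. Math. Soc., 2005.

\bibitem{RV} I. Reiten and M. Van den Bergh, Noetherian hereditary abelian categories satisfying Serre duality, {\it J. Amer. Math. Soc.} {\bf 15} (2002), 295--366.

\bibitem{SZ} D. R. Stephenson and J. J. Zhang, Growth of graded Noetherian rings, {\it Proc. Amer. Math. Soc.} {\bf 125} (1997), 1593--1605.

\bibitem{St} B. Strenner, Algebraic degrees of pseudo-Anosov stretch factors, {\it Geom. Funct. Anal.} {\bf 27} (2017), 1497--1539.

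\bibitem{VdB} M. Van den Bergh, Existence theorems for dualizing complexes over non-commutative graded and filtered rings, {\it J. Algebra} {\bf 195} (1997), 662--679.

\bibitem{vR} A.-C. van Roosmalen, Numerically finite hereditary categories with Serre duality, {\it Trans. Amer. Math. Soc.} {\bf 368} (2016), 7189--7238.

\bibitem{YZ} A. Yekutieli and J. J. Zhang, Serre duality for noncommutative projective schemes, {\it Proc. Amer. Math. Soc.} {\bf 125} (1997), 697--707.

\bibitem{Zh} J. J. Zhang, Non-Noetherian regular rings of dimension 2, {\it Proc. Amer. Math. Soc.} {\bf 126} (1998), 1645--1653.

\end{thebibliography}

\end{document}
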